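\documentclass[10pt,twoside]{amsart}

\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\CP}{\mathbb{CP}^1}
\newcommand{\SL}{\mathrm{SL}_2(\mathbb{C})}
\newcommand{\SU}{\mathrm{SU}_2}
\newcommand{\mas}{\mathfrak{m}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Closed surfaces with cone points]{Closed Hamiltonian stationary surfaces
of every genus with Schoen--Wolfson singularities}
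\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct closed Hamiltonian stationary Lagrangian surfaces in
$\bbS^2\times\bbS^2$ which are immersed except at finitely many
Schoen--Wolfson cone points. Every genus occurs with exactly two cone points,
both stable, and every Schoen--Wolfson cone occurs arbitrarily many times on a
surface which is not multiply covered. This answers the K\"ahler--Einstein case
of a question of Gaia, Orriols and Rivi\`ere.
\end{abstract}

\maketitle

\section{Introduction.}

A Lagrangian surface is Hamiltonian stationary if its area is critical under
Hamiltonian deformations \cite{Oh}. Schoen and Wolfson \cite{SchW} found that
Lagrangian area minimizers can have, besides branch points, isolated
singularities modeled on cones $C_{p,q}$, where $p\neq q$ are coprime positive
integers. The regularity theory was extended to critical points by Pigati and
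Rivi\`ere \cite{PigR}. The stable cones are those with $|p-q|=1$, and these
minimize area among Lagrangian disks \cite{GaiLO}.

Cone points obstruct the variational construction of minimal Lagrangian surfaces
in K\"ahler--Einstein manifolds, but few surfaces having them are known. Wolfson
\cite{Wol} showed that they occur on some minimizers in a K3 surface, see also
\cite{MicW}. The argument is indirect, and determines neither their number nor
their type. Disks in $\C^2$ with finitely many cone points were constructed by
Gaia, Orriols and Rivi\`ere \cite{GaiOR}, and with infinitely many by Gaia
\cite{Gai}. Among the open problems in \cite[Section I.1]{GaiOR} is to construct
\emph{closed} Hamiltonian stationary surfaces with isolated cone points in
$\C^2$, in Calabi--Yau manifolds or in K\"ahler--Einstein manifolds.

We solve this problem in the K\"ahler--Einstein manifold $\bbS^2\times\bbS^2$,
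with control of the genus and of the number and type of the singularities. For
each cone $C_{p,q}$ we obtain an infinite sequence of closed surfaces which have
no branch points, are not multiply covered, and all of whose singularities are
modeled on this cone, with one of its two orientations
(Theorem~\ref{thm:main}). The number of cone points is unbounded along the
sequence. At the other extreme, every genus occurs with just two cone points,
both stable (Corollary~\ref{cor:main}). The surfaces are critical for all
Lagrangian variations, as the minimizers of \cite{SchW} are, and yet they are not
minimal. We do not treat $\C^2$ or Calabi--Yau manifolds.

H\'elein and Romon \cite{HelR} extended the loop group method of \cite{DorPW} to
Hamiltonian stationary surfaces in Hermitian symmetric spaces. We apply it to a
Fuchsian potential on the thrice-punctured sphere, and pass to a branched cover,
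as is done for minimal surfaces in \cite{HelHT}. Two of the poles produce the cone
points, and the third closes up smoothly. The period problem is solved by
unitarizing the monodromy, with the method used for constant mean curvature
trinoids in \cite{SchKKR}. Unlike in that setting, the potential does not
determine where the resulting map is immersed. We exclude branch points by a
continuity argument and a maximum principle for the complex sine-Gordon equation.

\section{Lagrangian surfaces in $\bbS^2\times\bbS^2$}\label{sec:lag}

We identify $\bbS^2\times\bbS^2$ with $\X=\CP\times\overline{\CP}$, where the bar
reverses the complex structure. Both factors carry the metric
$|d\zeta|^2/(1+|\zeta|^2)^2$, and $\Omega$ denotes the K\"ahler form. Interchanging
the factors is an antiholomorphic isometry.

Along an oriented Lagrangian immersion $f$, let $\Theta$ be the section of the
canonical bundle of $\X$ which restricts to the area form. The \emph{Maslov form}
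$\mas$ is the real $1$--form with $\nabla\Theta=-i\,\mas\otimes\Theta$. It is
closed, and equals $\Omega(\vec H,df)$ up to a universal sign, where $\vec H$ is
the trace of the second fundamental form \cite{Daz}, \cite{SchW}. Hence the first
variation of area in the direction of a vector field $V$ along $f$ is, up to sign
and the conormal boundary integral,
\begin{equation}\label{eq:firstvar}
  \int\eta\wedge*\mas,\qquad \eta=\Omega(V,df).
\end{equation}

\vspace{1mm}
\noindent{\bf Cone points.}
Up to scaling and a unitary map, the Schoen--Wolfson cones are
\[
  C_{p,q}(re^{i\theta})=r^{\sqrt{pq}}
  \bigl(\sqrt q\,e^{ip\theta},\,\sqrt p\,e^{-iq\theta}\bigr)\in\C^2 .
\]
The Maslov index of $C_{p,q}$ is $p-q$. Complex conjugation of $\C^2$, or reversal
of the orientation, turns $C_{p,q}$ into a unitary image of $C_{q,p}$.

\begin{definition}
A map $f$ from a Riemann surface to $\X$ has a \emph{cone point of type $(p,q)$}
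at $z_0$ if
\[
  f=U\,C_{p,q}(re^{i\theta})+O\bigl(r^{\sqrt{pq}+\epsilon}\bigr)
\]
for some $\epsilon>0$ and some nonzero multiple $U$ of a unitary matrix, and the
estimate persists under repeated application of $r\partial_r$ and
$\partial_\theta$. Here $re^{i\theta}$ is a holomorphic coordinate centered at
$z_0$, and we use holomorphic coordinates on $\X$ which are centered and unitary
at $f(z_0)$.
\end{definition}

Since $pq>1$, such a map is $C^1$ at $z_0$.

\begin{definition}\label{def:stationary}
Let $\Sigma$ be a closed Riemann surface, and let $f:\Sigma\to\X$ be a smooth
conformal Lagrangian immersion away from a finite set of cone points. We call $f$
a \emph{closed stationary surface} if the first variation of area vanishes for
every field $V$ along $f$ such that $\eta$ is closed, and which is smooth away
from the cone points and agrees near each of them with a smooth Hamiltonian vector
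field of $\X$.
\end{definition}

A closed stationary surface is in particular Hamiltonian stationary.

\begin{lemma}\label{th:stationary}
Let $f$ be as in the first sentence of Definition~\ref{def:stationary}. Suppose
that $\mas$ is a constant multiple of $d\arg w$ for a meromorphic function $w$
whose zeros and poles are the cone points. Then $f$ is a closed stationary
surface.
\end{lemma}

\begin{proof}
The form $*\mas$ is a multiple of $d\log|w|$. On $\{\epsilon\le|w|\le1/\epsilon\}$
the integral \eqref{eq:firstvar} is therefore a multiple of the boundary integral
of $\log|w|\,\eta$. This vanishes for small $\epsilon$, since $|w|$ is constant on
each boundary circle and $\eta$ is exact near the cone points. The conormal
integral tends to zero with the length of the boundary.
\end{proof}

\noindent{\bf Rotational spheres.}
Genus zero can be handled by a rotational ansatz, of the kind used in
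\cite{CasLU}.

\begin{lemma}\label{th:sphere}
For coprime $p>q\geq1$, the map
\[
  f(\tau,\theta)=\Bigl(\bigl[\sqrt{p-q\sin^2\tau}:\sqrt q\,\sin\tau\,e^{ip\theta}
  \bigr],\ \bigl[\cos\tau:\sin\tau\,e^{iq\theta}\bigr]\Bigr),\quad 0\le\tau\le\pi,
\]
is a closed stationary surface of genus zero with two cone points, of types
$(p,q)$ and $(q,p)$.
\end{lemma}

\begin{proof}
Both components pull back the area form of $\CP$ to
$\tfrac q2\,d(\sin^2\tau)\wedge d\theta$, so $f$ is Lagrangian. The induced metric
is $\ell_1(\tau)^2d\tau^2+\ell_2(\tau)^2d\theta^2$, with $\ell_1,\ell_2>0$ for
$0<\tau<\pi$ and $\ell_1/\ell_2=(\sqrt{pq}\,\tau)^{-1}+O(\tau)$. So
$d\log r=(\ell_1/\ell_2)\,d\tau$ defines a holomorphic coordinate $re^{i\theta}$,
and $\tau$ is an odd analytic function of $r^{\sqrt{pq}}$ with nonzero derivative
at $0$. This gives a cone point of type $(p,q)$ at $\tau=0$, and likewise one of
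type $(q,p)$ at $\tau=\pi$.

The coefficients of $\mas$ depend only on $\tau$. The reflection
$\theta\mapsto-\theta$ is induced by an antiholomorphic isometry of $\X$, so it
reverses $\mas$. Being closed, $\mas$ is thus a constant multiple of $d\theta$, and
Lemma~\ref{th:stationary} applies.
\end{proof}

\section{Loop groups}\label{sec:loops}

Let $\sigma=\diag(1,-1)$, let $E_{12},E_{21}$ be the off-diagonal matrix units and
let $e_1=(1,0)^t$. Denote by $\Lambda\SL$ the group of loops $\bbS^1\to\SL$ of
Sobolev class $H^1$, and by $\Lambda\SU$ the subgroup of unitary loops. The
subgroup $\Lambda^+$ consists of the loops which extend holomorphically to the unit
disk, and whose value at $\lambda=0$ is upper triangular with positive diagonal.

\vspace{1mm}
\noindent{\bf Iwasawa decomposition.}
Multiplication $\Lambda\SU\times\Lambda^+\to\Lambda\SL$ is a diffeomorphism
\cite{PreS}, \cite{DorPW}. We write $\Psi=F\,\Psi_+$, call $F$ the \emph{unitary
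factor} of $\Psi$, and put
\[
  H(\Psi)=\Psi_+(0)^*\,\Psi_+(0),\qquad u(\Psi)=H(\Psi)_{12}.
\]
Neither changes when $\Psi$ is multiplied on the left by a unitary loop. Part (i)
of the next lemma is the classical extremal property of Szeg\H{o}.

\begin{lemma}\label{th:szego}
Let $\Psi\in\Lambda\SL$.

\noindent{\rm(i)} For $\mathbf x\in\C^2$, the number
$\mathbf x^*H(\Psi)\,\mathbf x$ is the least mean value on $\bbS^1$ of
$|\Psi\mathbf y|^2$, among all $\mathbf y$ in the Hardy space with
$\mathbf y(0)=\mathbf x$.

\noindent{\rm(ii)} If $G\in\Lambda\SL$ extends holomorphically to the disk, then
$H(\Psi G)=G(0)^*H(\Psi)\,G(0)$. If moreover $G(0)$ is positive and diagonal, then
$u(\Psi G)=u(\Psi)$.

\noindent{\rm(iii)} If $Y\in\Lambda\SL$ and
$\sup_{\bbS^1}\|Y-\Id\|\le\epsilon\le1$, then
\[
  |u(Y\Psi)-u(\Psi)|\le3\epsilon\,(1+|u(\Psi)|^2)^{1/2}.
\]

\noindent{\rm(iv)} Let $g\in\C$, $\lambda_0\in(-1,0)$ and
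$l=\lambda_0^2/(1-\lambda_0^2)$. Then
\[
  u\Bigl(\Id+\frac{g\lambda}{\lambda-\lambda_0}E_{12}\Bigr)
  =\frac{g}{1+l(1+l)|g|^2}.
\]
\end{lemma}

\begin{proof}
We have $|\Psi\mathbf y|=|\Psi_+\mathbf y|$ on $\bbS^1$, and $\Psi_+\mathbf y$ is an
arbitrary Hardy function with value $\Psi_+(0)\mathbf x$ at $0$. This proves (i),
and (ii) follows. In (iii), part (i) gives
$(1-\epsilon)^2H\le H(Y\Psi)\le(1+\epsilon)^2H$ for $H=H(\Psi)$. So the
off-diagonal entries differ by at most $3\epsilon(H_{11}H_{22})^{1/2}$, and
$H_{11}H_{22}=1+|u(\Psi)|^2$.

For (iv), fix $z=y_2(\lambda_0)$. The first component of $\Psi\mathbf y$ is the sum
of $g\lambda_0z/(\lambda-\lambda_0)$ and an arbitrary Hardy function with value
$x_1+gz$ at $0$. Minimizing over $y_1$ and $y_2$ leaves
\[
  |x_1+gz|^2+l\,|gz|^2+|x_2|^2+l^{-1}|z-x_2|^2 .
\]
The minimum over $z$ is a Hermitian form in $\mathbf x$, whose coefficient of
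$\bar x_1x_2$ is the stated value.
\end{proof}

\section{Holomorphic potentials}\label{sec:pot}

The following is the Weierstra{\ss} representation of \cite{HelR} for the target
$\X$, written with untwisted $2\times2$ loops.

\begin{lemma}\label{th:dpw}
Let $\xi=\sum_{j\ge-1}\lambda^j\xi_j$ be a holomorphic $1$--form with values in the
Lie algebra of $\Lambda\SL$, such that $\xi_{-1}$ is upper triangular with diagonal
$(\beta,-\beta)$. Let $\Psi$ be a solution of $d\Psi=\Psi\xi$ in $\Lambda\SL$ with
unitary factor $F$. Then
\begin{equation}\label{eq:f}
  f=\bigl([F|_{\lambda=1}\,e_1],\ [F|_{\lambda=-1}\,e_1]\bigr)
\end{equation}
is a weakly conformal Lagrangian map to $\X$, and $\mas=-8\im\beta$ wherever $f$ is
immersed. It is immersed at each point where
\begin{enumerate}
\item[(a)] the entry $A=\bigl(\Psi_+(0)\,\xi_{-1}\Psi_+(0)^{-1}\bigr)_{12}$ is
  nonzero, or
\item[(b)] $\xi_{-1}=0$ and $(\xi_0)_{21}\neq0$.
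\end{enumerate}
Multiplying $\Psi$ on the right by an upper triangular matrix function independent
of $\lambda$ does not change $f$.
\end{lemma}

\begin{proof}
The form $\alpha=F^{-1}dF=\Psi_+\xi\Psi_+^{-1}-d\Psi_+\Psi_+^{-1}$ is
skew-Hermitian on $\bbS^1$ and contains no power of $\lambda$ below $-1$. As
$\Psi_+(0)$ is upper triangular,
\[
  \alpha_{11}=\lambda^{-1}\beta+\alpha^0-\lambda\bar\beta,\qquad
  \alpha_{21}=B-\lambda\bar A,
\]
where $A$ and $B$ have type $(1,0)$ and $\alpha^0$ is independent of $\lambda$. At a
zero of $\xi_{-1}$, the form $B$ is a positive multiple of $(\xi_0)_{21}$.

For fixed $\lambda$, the form $\alpha_{21}$ is a unitary coframe of $\CP$ along
$[Fe_1]$, with connection form $2\alpha_{11}$. So $\omega_1=B-\bar A$ and
$\omega_2=\bar B+A$ form a unitary coframe of $\X$ along $f$. We find
\begin{gather*}
  |\omega_1|^2+|\omega_2|^2=2(|A|^2+|B|^2),\qquad
  \omega_1\wedge\bar\omega_1+\omega_2\wedge\bar\omega_2=0,\\
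  \omega_1\wedge\omega_2=A\wedge\bar A+B\wedge\bar B .
\end{gather*}
Thus $f$ is weakly conformal and Lagrangian, it is immersed unless $A=B=0$, and
$\Theta=i\,\omega_1\wedge\omega_2$. The connection form of $\Theta$ is
$2(\alpha_{11}|_{\lambda=1}-\alpha_{11}|_{\lambda=-1})=8i\im\beta$. Finally, an
upper triangular factor changes $F$ only by a diagonal unitary matrix on the right.
\end{proof}

\section{Unitarization of the monodromy}\label{sec:unit}

Throughout Sections \ref{sec:unit}--\ref{sec:branch} we assume that
\begin{equation}\label{eq:range}
  0<\gamma<\nu\le\tfrac12,\qquad\gamma\le\tfrac14,
\end{equation}
and put $a=\sqrt{\nu+\gamma}$, $b=\sqrt{\nu-\gamma}$ and $\varrho=ab$. When we vary
$\nu$, it is always in an interval $(0,\nu_*]$ on which \eqref{eq:range} holds, and
\emph{with the ratio $\gamma/\nu$ fixed}. Let
$x=\frac12(\lambda+\lambda^{-1})$ and $y=\frac12(\lambda-\lambda^{-1})$.

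\begin{definition}
On $M=\C\setminus\{0,1\}$ define the potential
\[
  \xi=R\,\frac{dw}{w}+\gamma\sigma\,\frac{dw}{1-w},\qquad
  R=\frac12\begin{pmatrix}\gamma+\nu x&\varrho y\\
  -\varrho y&-\gamma-\nu x\end{pmatrix}.
\]
\end{definition}

The eigenvalues of $R$ are $\pm\mu$, where $2\mu=\nu+\gamma x$. On $\bbS^1$ we have
$0<2\mu<1$. Since $\gamma\sigma-R(\lambda)=R(-\lambda)$, the potential is invariant
under $(w,\lambda)\mapsto(1/w,-\lambda)$. It also has real coefficients, and is
diagonal at $\lambda=\pm1$.

The matrices
\[
  S=\frac1{\sqrt{2\gamma}}\begin{pmatrix}a(1+\lambda)&b+\nu\lambda/b\\
  b(1-\lambda)&a-\nu\lambda/a\end{pmatrix},\qquad
  T=S(0)=\frac1{\sqrt{2\gamma}}\begin{pmatrix}a&b\\b&a\end{pmatrix}
\]
have determinant $1$. The first column of $S$ is an eigenvector of $R$ for $\mu$,
and $T$ diagonalizes the coefficient of $\lambda^{-1}$:
\begin{equation}\label{eq:leading}
  T^{-1}\xi_{-1}T=\beta\sigma,\qquad\beta=\frac\gamma4\,\frac{dw}{w}.
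\end{equation}
Hence $S^{-1}RS=\mu\sigma+\varpi E_{12}$ for a polynomial $\varpi(\lambda)$. Put
$\psi_0=\varpi/(2\mu)$, $N=\Id+\psi_0E_{12}$ and $L=NS^{-1}$, so that
$LRL^{-1}=\mu\sigma$. The only zero of $\mu$ in the closed unit disk is the simple
zero
\[
  \lambda_0=\frac{b-a}{a+b},\qquad\text{which satisfies}\quad
  \nu+\gamma\lambda_0=\varrho .
\]
As $R(\lambda_0)\neq0$, we have $\varpi(\lambda_0)\neq0$. So in the closed disk
$\psi_0$ has exactly one pole, which is simple and lies at $\lambda_0$, and
$\psi_0(0)=0$. Note that $S$, $N$ and $\lambda_0$ do not change when $\nu$ varies.

For $\lambda$ near $\bbS^1$ the singularity $w=0$ is non-resonant. So $\xi$ has a
solution
\[
  \Phi_0=w^{\mu\sigma}L\,P(w),\qquad P(0)=\Id,
\]
with $P$ holomorphic on $\C\setminus[1,\infty)$, and analytic in $(\nu,\lambda)$
near $[0,\nu_*]\times\bbS^1$.

We now unitarize the monodromy as in \cite{SchKKR}: the traces show that it is
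unitarizable for each $\lambda$ (compare \cite{Gol}), and the invariant Hermitian
form is then factored. The general theorem in \cite{SchKKR} allows the unitarizer
to degenerate on $\bbS^1$. We need to exclude this, so we argue directly.

\begin{theorem}\label{thm:unit}
There is a diagonal loop $D\in\Lambda^+$ such that $\Phi=D\,\Phi_0$ has monodromy in
$\Lambda\SU$. It depends continuously on $\nu$, and extends continuously to
$\nu=0$. For $\lambda\in\bbS^1\setminus\{\pm1\}$ the monodromy is irreducible.
\end{theorem}

\begin{proof}
The monodromy of $\Phi_0$ is generated by $M_0=e^{2\pi i\mu\sigma}$ and a matrix
$M_1=(m_{jk})$ belonging to $w=1$. Put $\vartheta_0=2\pi\mu(\lambda)$,
$\vartheta_1=2\pi\gamma$ and $\vartheta_\infty=2\pi\mu(-\lambda)$. The residues of
$\xi$ show that $M_1$ has trace $2\cos\vartheta_1$ and $M_0M_1$ has trace
$2\cos\vartheta_\infty$. Solving for the diagonal of $M_1$, we get on $\bbS^1$
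\[
  m_{11}=\overline{m_{22}}=\cos\vartheta_1
  +i\,\frac{\cos\vartheta_0\cos\vartheta_1-\cos\vartheta_\infty}{\sin\vartheta_0}.
\]
From $\det M_1=1$ it follows that
\begin{align*}
  -m_{12}m_{21}
  &=\frac{\bigl(\cos(\vartheta_0-\vartheta_1)-\cos\vartheta_\infty\bigr)
    \bigl(\cos\vartheta_\infty-\cos(\vartheta_0+\vartheta_1)\bigr)}
    {\sin^2\vartheta_0}\\
  &=\frac{4\sin\pi(\nu-\gamma)\,\sin\pi(\nu+\gamma)\,
    \sin\pi\gamma(1-x)\,\sin\pi\gamma(1+x)}{\sin^2\pi(\nu+\gamma x)} .
\end{align*}
By \eqref{eq:range}, this is $\nu^2(1-x^2)$ times a strictly positive analytic
function on $[0,\nu_*]\times\bbS^1$. In particular the monodromy is irreducible for
$\nu>0$ and $\lambda\neq\pm1$.

At $\nu=0$ we have $M_1=\Id$. At $\lambda=\pm1$ the potential is diagonal, so $M_1$
commutes with $M_0$ and is diagonal too. Therefore
$m_{12}=i\nu y\,\hat m_{12}$ and $m_{21}=i\nu y\,\hat m_{21}$ with analytic
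$\hat m_{12},\hat m_{21}$. On $\bbS^1$ the factor $i\nu y$ is real with square
$\nu^2(1-x^2)$, so $\hat m_{12}\hat m_{21}<0$ on all of $[0,\nu_*]\times\bbS^1$. Hence
$-\hat m_{21}/\overline{\hat m_{12}}$ is positive and analytic there. It equals
$|\delta|^2$ for a unique function $\delta$ which is holomorphic and nonzero on the
closed disk with $\delta(0)>0$, and $\delta$ is continuous in $\nu\in[0,\nu_*]$.

Let $D=\diag(\delta^{1/2},\delta^{-1/2})$. It commutes with $M_0$, and
$DM_1D^{-1}$ is unitary because $\delta^{-1}m_{21}=-\overline{\delta m_{12}}$.
\end{proof}

From now on $F$ is the unitary factor of $\Phi T$, the map $f$ is given by
\eqref{eq:f}, and $u=u(\Phi T)$. By uniqueness of the Iwasawa decomposition, $F$ has
the same monodromy as $\Phi$, and $u$ is a single-valued function on $M$. It is
jointly continuous in $(\nu,w)$. Lemma~\ref{th:dpw} and \eqref{eq:leading} give
\begin{equation}\label{eq:A}
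  \mas=-2\gamma\,d\arg w,\qquad A=-2u\beta .
\end{equation}

\begin{lemma}\label{th:symmetry}
We have $u(1/w)=u(w)$ and $u(\bar w)=\overline{u(w)}$. The maps $f(1/w)$ and $f(w)$
differ by an antiholomorphic isometry of $\X$.
\end{lemma}

\begin{proof}
Both $\Phi(1/w,-\lambda)$ and $\overline{\Phi(\bar w,\bar\lambda)}$ are solutions
with unitary monodromy. By irreducibility, each is of the form $U(\lambda)\Phi$ with
$U$ unitary for $\lambda\neq\pm1$, and hence for all $\lambda\in\bbS^1$. As $T$ is
real, the statements on $u$ follow. We also get
$F(1/w,-\lambda)=U(\lambda)F(w,\lambda)$, so $f(1/w)$ arises from $f(w)$ by rotating
and interchanging the factors.
\end{proof}

\section{Asymptotics at the poles}\label{sec:asymptotics}

As in the study of Delaunay ends \cite{KilRS}, we compare $\Phi$ with the solution
determined by the residue. Write $w=e^t$ and $t=s+i\varphi$. Let
$\lambda_1\in(0,1)$ be the solution of $2\mu=1$ in the unit disk. Then
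\[
  \varrho_1:=1-\nu-\gamma\lambda_1=\sqrt{(1-\nu)^2-\gamma^2}\ \geq\ \varrho,
\]
with equality only for $\nu=\frac12$, in which case $\lambda_1=-\lambda_0$. Since
$0<\varrho<\frac12$, we can choose $\kappa$ with
$\varrho<\kappa<\min(2\varrho,\frac12)$.

\begin{lemma}\label{th:zero}
There are constants $c_0\neq0$ and $c_1$ such that, with $g_0=c_0e^{\varrho s}$ and
$g_1=c_1e^{\varrho_1s+i\varphi}$, we have as $s\to-\infty$
\begin{align}
  u&=g_0+\bar g_1+O(e^{\kappa s}),\label{eq:uzero}\\
  \frac{F_{21}}{F_{11}}\Big|_{\lambda=\pm1}&=e^{-i(\nu\pm\gamma)\varphi}
  \Bigl(\frac{g_1}{1\mp\lambda_1}\mp\frac{\lambda_0\,\bar g_0}{1\mp\lambda_0}\Bigr)
  +O(e^{\kappa s}).\label{eq:fzero}
\end{align}
The error estimates hold for all derivatives in $s$ and $\varphi$. They are locally
uniform in $\nu$, and $c_0,c_1$ are continuous in $\nu$.
\end{lemma}

\begin{proof}
We have $Dw^{\mu\sigma}=U\calE$, where
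\[
  U=\exp\Bigl(\bigl(\tfrac i2\nu\varphi+\tfrac\gamma4(\lambda^{-1}t-\lambda\bar t\,)
  \bigr)\sigma\Bigr)\in\Lambda\SU,\qquad
  \calE=D\,e^{s(\nu+\gamma\lambda)\sigma/2}\in\Lambda^+ .
\]
Thus $\Phi S=U\calE N\widetilde P$ with $\widetilde P=S^{-1}PS$. Since
$S^{-1}T\in\Lambda^+$ equals $\Id$ at $\lambda=0$, we may compute $F$ and $u$ from
$\Phi S$.

Conjugation by $\calE$ multiplies the $(1,2)$ entry by
$\varepsilon=\delta e^{s(\nu+\gamma\lambda)}$ and the $(2,1)$ entry by
$\varepsilon^{-1}$. The loops $\varepsilon$ and $w\varepsilon^{-1}$ have $H^1$ norms
\begin{equation}\label{eq:sizes}
  O\bigl(|s|\,e^{(\nu-\gamma)s}\bigr)\quad\text{and}\quad
  O\bigl(|s|\,e^{(1-\nu-\gamma)s}\bigr),
\end{equation}
and so do their derivatives in $s$ and $\varphi$. All estimates below are meant in
this sense. By \eqref{eq:range}, the second exponent is at least
$\frac14>\frac\kappa2$, and the sum of the two is $1-2\gamma\ge\frac12>\kappa$.

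Write $\widetilde P=\Id+wP'+O(w^2)$. The differential equation gives
$P'+[S^{-1}RS,P']=\gamma S^{-1}\sigma S$, and hence
\[
  \psi_1:=P'_{21}=-\varrho\,\frac{1-\lambda^2}{1-2\mu}.
\]
This function vanishes at $0$, and its only pole in the closed disk is a simple pole
at $\lambda_1$. We split off the poles:
\[
  \varepsilon\psi_0=\frac{g_0\lambda}{\lambda-\lambda_0}+\psi_0^+,\qquad
  w\varepsilon^{-1}\psi_1=\frac{g_1\lambda}{\lambda-\lambda_1}+\psi_1^+ .
\]
Here $\psi_0^+,\psi_1^+$ are holomorphic on the disk and vanish at $0$, and
$g_0,g_1$ have the stated form with
\begin{equation}\label{eq:c0}
  c_0=\lambda_0^{-1}\delta(\lambda_0)\Res_{\lambda_0}\psi_0\neq0,\qquad
  c_1=\lambda_1^{-1}\delta(\lambda_1)^{-1}\Res_{\lambda_1}\psi_1 .
\end{equation}
Since $\varrho\ge\nu-\gamma$ and $\varrho_1\ge1-\nu-\gamma$, the loops
$\psi_0^+,\psi_1^+$ obey the respective bounds \eqref{eq:sizes}. With
$N_+=\Id+\psi_0^+E_{12}$ we obtain
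\begin{equation}\label{eq:Y}
  \Phi S=U\,Y\,N_+\calE,\qquad
  Y=\Bigl(\Id+\frac{g_0\lambda}{\lambda-\lambda_0}E_{12}\Bigr)\,
  N_+\bigl(\calE\widetilde P\calE^{-1}\bigr)N_+^{-1}.
\end{equation}
The loop $N_+\calE$ lies in $\Lambda^+$ and is diagonal at $0$. So $u=u(Y)$, and $F$
is $U$ times the unitary factor of $Y$.

Now $\calE\widetilde P\calE^{-1}=\Id+w\varepsilon^{-1}\psi_1E_{21}+O(e^{\kappa s})$,
and conjugation by $N_+$ changes this only by $O(e^{\kappa s})$. Both $g_0$ and
$w\varepsilon^{-1}$ are $O(e^{\kappa s/2})$. Hence $Y-\Id=O(e^{\kappa s/2})$, and
\begin{gather*}
  Y=\Id+Z+g_0E_{12}+\psi_1^+E_{21}+O(e^{\kappa s}),\\
  Z=\frac{g_0\lambda_0}{\lambda-\lambda_0}E_{12}
   +\frac{g_1\lambda}{\lambda-\lambda_1}E_{21}.
\end{gather*}
On $\bbS^1$ the adjoint of $Z$ is
\[
  Z^*=\frac{\bar g_1}{1-\lambda_1\lambda}E_{12}
     +\frac{\bar g_0\lambda_0\lambda}{1-\lambda_0\lambda}E_{21},
\]
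which lies in the Lie algebra of $\Lambda^+$. Since the Iwasawa decomposition is
smooth, the factors of $Y$ are
\[
  \Id+Z-Z^*+O(e^{\kappa s})\quad\text{and}\quad
  \Id+Z^*+g_0E_{12}+\psi_1^+E_{21}+O(e^{\kappa s}).
\]
Evaluating the second at $\lambda=0$ gives \eqref{eq:uzero}. Evaluating the first at
$\lambda=\pm1$, where $U_{22}/U_{11}=e^{-i(\nu\pm\gamma)\varphi}$, gives
\eqref{eq:fzero}. All the data are continuous in $\nu$, whence the uniformity.
\end{proof}

\begin{lemma}\label{th:one}
There is a real function $u_1\ge\varrho/\gamma$ such that $u/u_1\to1$ as $w\to1$,
locally uniformly in $\nu$.
\end{lemma}

\begin{proof}
As $0<2\gamma<1$, the singularity $w=1$ is non-resonant. So
$\Phi=C\,(1-w)^{-\gamma\sigma}Q(w)$ for a loop $C$, with $Q$ holomorphic on
$\C\setminus(-\infty,0]$ and $Q(1)=\Id$. The monodromy
$Ce^{-2\pi i\gamma\sigma}C^{-1}$ is unitary, so $C^*C$ is diagonal. Hence $C$ is a
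unitary loop times a diagonal loop in $\Lambda^+$.

For $\Psi_1=C(1-w)^{-\gamma\sigma}T$ it follows that
$H(\Psi_1)=T^*\diag(r,r^{-1})\,T$ with some $r=r(w)>0$. Thus
\[
  u_1:=u(\Psi_1)=\frac{\varrho}{2\gamma}\,(r+r^{-1})\ge\frac\varrho\gamma .
\]
We have $\Phi T=Y_1\Psi_1$ with
\begin{equation}\label{eq:Y1}
  Y_1=C(1-w)^{-\gamma\sigma}Q\,(1-w)^{\gamma\sigma}C^{-1}
  =\Id+O\bigl(|1-w|^{1-2\gamma}\bigr),
\end{equation}
and Lemma~\ref{th:szego}(iii) gives the claim.
\end{proof}

\section{Branch points}\label{sec:branch}

By \eqref{eq:A}, the map $f$ is immersed wherever $u\neq0$. The aim of this section
is the following.

\begin{theorem}\label{thm:nozero}
The function $u$ has no zeros on $M$.
\end{theorem}

The proof rests on four lemmas. The first shows that $u$, after a change of phase,
solves the complex sine-Gordon equation of Pohlmeyer \cite{Poh} and Lund and Regge
\cite{LunR}. Let $K=w/(1-w)^2$ be the Koebe function.

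\begin{lemma}\label{th:csg}
For any local branch of $\arg K$, the function $v=u\,e^{i\nu\arg K}$ satisfies
\begin{equation}\label{eq:csg}
  v_{ss}+v_{\varphi\varphi}=\frac{\bar v\,(v_s^2+v_\varphi^2)}{1+|v|^2}
  -\gamma^2(1+|v|^2)\,v .
\end{equation}
\end{lemma}

\begin{proof}
We have $\xi_0=\frac\gamma2\sigma\,d\log K$ and $(T^{-1}\sigma T)_{11}=\nu/\gamma$.
So $\Psi=\Phi TK^{-\nu\sigma/2}$ has a potential
$\lambda^{-1}\beta\sigma+\eta_0+O(\lambda)$ with $\eta_0$ off-diagonal. By
Lemma~\ref{th:szego}(ii),
\[
  H:=H(\Psi)=\begin{pmatrix}h_1&v\\\bar v&h_2\end{pmatrix},\qquad h_1h_2=1+|v|^2 .
\]
Let $G=\Psi_+(0)$. The Maurer--Cartan form of the unitary factor of $\Psi$ is
skew-Hermitian. Its coefficient of $\lambda^{-1}$ is $\beta\,G\sigma G^{-1}$, and its
constant term has $(0,1)$ part $-\bar\partial G\,G^{-1}$. Hence the Maurer--Cartan
form of $\Psi\Psi_+^{-1}G$ is
\[
  \lambda^{-1}\beta\sigma+H^{-1}\partial H-\lambda\bar\beta\,H^{-1}\sigma H .
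\]
The constant term of its Maurer--Cartan equation reads
\begin{equation}\label{eq:H}
  (H^{-1}H_t)_{\bar t}=-\tfrac{\gamma^2}{16}\,[\sigma,H^{-1}\sigma H].
\end{equation}
On the other hand $G^{-1}\Psi_+=\Id+\lambda G'+O(\lambda^2)$, so
$H^{-1}\partial H=\eta_0+[G',\sigma]\beta$ is off-diagonal.

Write $H^{-1}H_t=n_1E_{12}+n_2E_{21}$. Then $v_t=h_1n_1$, $(h_1)_t=vn_2$ and
$(\bar v)_t=h_2n_2$, so $(h_1)_{\bar t}=\bar v\,v_{\bar t}/h_2$. The $(1,2)$ entry of
\eqref{eq:H} is $(n_1)_{\bar t}=-\frac14\gamma^2h_2v$. Therefore
\[
  v_{t\bar t}=(h_1)_{\bar t}\,n_1+h_1(n_1)_{\bar t}
  =\frac{\bar v\,v_tv_{\bar t}}{1+|v|^2}-\frac{\gamma^2}4(1+|v|^2)\,v .\qedhere
\]
\end{proof}

We use two consequences of \eqref{eq:csg}. Where $v\neq0$, its phase $\chi$ satisfies
the conformally invariant equation
\begin{equation}\label{eq:phase}
  \operatorname{div}(\rho\nabla\chi)=0,\qquad\rho=\frac{|v|^2}{1+|v|^2}<1 .
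\end{equation}
Further, if $v=X+iX'$, then the real part of $\bar v(v_s^2+v_\varphi^2)$ is
\[
  X\bigl(|\nabla X|^2-|\nabla X'|^2\bigr)+2X'\,\nabla X'\cdot\nabla X .
\]
So $X=\re v$ solves a scalar linear equation
$\Delta X+\mathbf b\cdot\nabla X+\mathbf cX=0$ with smooth coefficients. By the strong
maximum principle, if $X\ge0$ on a connected open set, then $X>0$ or $X\equiv0$
there. The same holds for $v$ times a constant of modulus one.

Let $\calD=\{|w|\le1,\ \im w\ge0\}$ and $\calD'=\calD\setminus\{0,1\}$. On $\calD'$ we
take $0\le\arg K\le\pi$. Then $\arg K=0$ on the interval $(0,1)$, and $\arg K=\pi$ on
the rest of the boundary. We say that the \emph{sector condition} holds if
\[
  v(\calD')\subset\{re^{i\chi}:r\ge0,\ 0\le\chi\le\pi\nu\}.
\]

\begin{lemma}\label{th:sector1}
If $\nu<\frac12$ and $u$ has no zeros, then the sector condition holds.
\end{lemma}

\begin{proof}
As $\varrho_1>\varrho$, Lemmas \ref{th:zero} and \ref{th:one} show that $u/|u|$
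extends continuously to $\calD$, with value $1$ at $w=1$. It is real on
$\partial\calD$ by Lemma~\ref{th:symmetry}, and so equals $1$ there. Thus $u$ has a
continuous argument on $\calD$ which vanishes on $\partial\calD$. The phase
$\chi=\arg u+\nu\arg K$ is then bounded, and takes only the values $0$ and $\pi\nu$ on
$\calD'\cap\partial\calD$.

Let $\chi_+=\max(\chi-\pi\nu,0)$. Choose cutoff functions $\phi_j$ which vanish near
$0$ and $1$, with $\phi_j\to1$ on $\calD'$ and $\int|\nabla\phi_j|^2\to0$. Testing
\eqref{eq:phase} with $\phi_j^2\chi_+$ gives
\[
  \int\rho\,\phi_j^2\,|\nabla\chi_+|^2\le4\sup\chi_+^2\int|\nabla\phi_j|^2\to0 .
\]
So $\chi_+$ is constant, and hence zero. In the same way $\chi\ge0$.
\end{proof}

\begin{lemma}\label{th:sector2}
If the sector condition holds, then $u$ has no zeros.
\end{lemma}

\begin{proof}
Since $\nu\le\frac12$, both $v$ and $v'=e^{-i\pi\nu}v$ have nonnegative real part on
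$\calD'$. The function $v$ continues to the slit disk $\{|w|<1\}\setminus(-1,0]$, with
$v(\bar w)=\overline{v(w)}$. So $\re v\ge0$ there. By Lemma~\ref{th:one} it is positive
at real points near $1$, and hence it is positive on the whole slit disk.

Similarly $v'=u\,e^{i\nu\arg(-K)}$ continues to $\C\setminus[0,\infty)$, with
$|\arg(-K)|<\pi$. It satisfies $v'(1/w)=v'(w)$ and $v'(\bar w)=\overline{v'(w)}$, so
$\re v'\ge0$ there. On the unit circle $v'=u$, which is positive near $1$. Hence
$\re v'>0$ on $\C\setminus[0,\infty)$. These two domains cover $\calD'$, and
Lemma~\ref{th:symmetry} gives the claim.
\end{proof}

\begin{lemma}\label{th:small}
For sufficiently small $\nu$, the function $u$ has no zeros.
\end{lemma}

\begin{proof}
It suffices to consider $w\in\calD'$. The constants below are independent of small
$\nu$. By Theorem~\ref{thm:unit}, the loops $D^{\pm1}$ are bounded as $\nu\to0$, and
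the number $c_0$ in \eqref{eq:c0} is bounded away from $0$ and $\infty$. Note also
that $\xi$ is $\nu$ times a fixed potential.

If $\re w\le\frac12$, then $P-\Id=O(\nu|w|)$. So $\Phi T=Y_0\Psi_0$ with
$\Psi_0=Dw^{\mu\sigma}LT$ and
\[
  Y_0=Dw^{\mu\sigma}LPL^{-1}w^{-\mu\sigma}D^{-1}=\Id+O\bigl(\nu|w|^{1/2}\bigr)
\]
on $\bbS^1$. Equation \eqref{eq:Y} with $\widetilde P=\Id$ and
Lemma~\ref{th:szego}(iv) give $u(\Psi_0)=g_0/(1+l(1+l)|g_0|^2)$. This is bounded, and
its modulus is at least a positive constant times $|w|^\varrho\ge|w|^{1/2}$. By
Lemma~\ref{th:szego}(iii), $u\neq0$ for small $\nu$.

If $\re w\ge\frac12$, then $Q-\Id=O(\nu|1-w|)$. The loops $C^{\pm1}$ in the proof of
Lemma~\ref{th:one} are bounded, as one sees by evaluating $\Phi$ at $w=\frac12$. So
$Y_1=\Id+O(\nu)$ in \eqref{eq:Y1}. Since $u_1\ge\varrho/\gamma$, which is independent
of $\nu$, again $u\neq0$ for small $\nu$.
\end{proof}

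\begin{proof}[Proof of Theorem \ref{thm:nozero}]
Let $\nu_*$ be the given value of $\nu$, and let $I$ be the set of $\nu\in(0,\nu_*)$
for which $u$ has no zeros. It is not empty, by Lemma~\ref{th:small}.

The set $I$ is open. Indeed, for $\nu<\frac12$ we have $\varrho_1>\varrho$, so Lemmas
\ref{th:zero} and \ref{th:one} give punctured neighborhoods of $0$ and $1$ which are
free of zeros for all nearby $\nu$. The rest of $\calD'$ is compact.

The sector condition holds on $I$ by Lemma~\ref{th:sector1}, and it passes to limits.
By Lemma~\ref{th:sector2}, $u$ has no zeros for any $\nu$ in the closure of $I$ in
$(0,\nu_*]$. Therefore $I=(0,\nu_*)$, and $u$ has no zeros for $\nu=\nu_*$.
\end{proof}

\section{Closed surfaces with cone points}\label{sec:closed}

For rational $\nu$ and $\gamma$, the monodromy at $\lambda=\pm1$ is finite, so $f$ is
defined on a finite cover of $M$. It remains to choose the parameters so that $f$
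extends in the required way to the compactification.

\begin{theorem}\label{thm:main}
Let $p>q\ge1$ be coprime and $k=p-q$. Let $n$ be an integer with $kn\ge p+q$, and put
$d=n/\gcd(n,p+q)$. Then there is a closed stationary surface
$f:\Sigma\to\bbS^2\times\bbS^2$ of genus
\[
  1+\tfrac12\,d\,(kn-k-2)
\]
with exactly $2d$ cone points, $d$ of type $(p,q)$ and $d$ of type $(q,p)$. It is an
immersion at all other points, it is not minimal, and it does not factor through a
holomorphic map of degree greater than one onto another closed Riemann surface.
\end{theorem}

\begin{proof}
Note that $n\ge2$. Put
\[
  c=kn,\qquad\gamma=\frac k{2c}=\frac1{2n},\qquad\nu=\frac{p+q}{2c}.
\]
Then \eqref{eq:range} holds, and $a^2=p/c$, $b^2=q/c$, $\varrho=\sqrt{pq}/c$.

\emph{The Riemann surface.} At $\lambda=\pm1$ we have
$\xi=\frac12\sigma\,d\log h_\pm$, where
\[
  h_+=w^{p/c}(1-w)^{-k/c},\qquad h_-=w^{-q/c}(1-w)^{-k/c}.
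\]
If $h_\pm$ is multiplied by $e^{i\vartheta}$ along a closed curve, then the monodromy
of $F|_{\lambda=\pm1}$ rotates $\CP$ by the angle $\vartheta$ about a fixed axis. Let
$w:\Sigma\to\CP$ be the closed Riemann surface of the pair $(h_+,h_-)$. It is a Galois
cover, whose group $\Gamma\subset(\Z/c\Z)^2$ is generated by $(p,-q)$ and $(k,k)$. The
group $\Gamma$ acts faithfully on $\X$ by rotations of the factors, and $f$ descends
to an equivariant map on $w^{-1}(M)$. This is a conformal Lagrangian immersion, by
Lemma~\ref{th:dpw}, \eqref{eq:A} and Theorem~\ref{thm:nozero}.

The local monodromies at $0,1,\infty$ are $(p,-q)$, $(-k,-k)$, $(-q,p)$, of orders
$c,n,c$. The surjection $(j_1,j_2)\mapsto qj_1+pj_2$ onto $\Z/c\Z$ has kernel
generated by $(p,-q)$, and sends $(k,k)$ to an element of order $d$. So $|\Gamma|=cd$,
and there are $d$ points over each of $0$ and $\infty$. By the Riemann--Hurwitz
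formula, the genus $g$ satisfies $2g-2=cd\,(1-\frac2c-\frac1n)=d\,(kn-k-2)$.

\emph{The points over $w=1$.} Here $z$ with $z^n=1-w$ is a coordinate on $\Sigma$. Let
\[
  G_1=\diag(z^{1/2},z^{-1/2}),\qquad G_2=\Id+\tfrac ba\,z\,E_{21}.
\]
Then $T^{-1}G_1G_2$ is upper triangular, so $\Phi G_1G_2$ induces the same map $f$.
Since $\gamma\,dw/(1-w)=-dz/(2z)$, its potential is
\[
  \hat\xi=-\frac{n\,z^{n-2}}{1-z^n}\;G_2^{-1}
  \begin{pmatrix}zR_{11}&R_{12}\\z^2R_{21}&zR_{22}\end{pmatrix}G_2\,dz
  +\frac ba\,E_{21}\,dz .
\]
This is holomorphic at $z=0$, and $\hat\xi_{-1}$ is upper triangular. So $f$ extends
smoothly. If $n=2$, then $\hat\xi_{-1}(0)$ is a nonzero multiple of $E_{12}\,dz$, and
(a) of Lemma~\ref{th:dpw} holds at $z=0$. If $n\ge3$, then (b) holds. In both cases
$f$ is immersed there.

\emph{The points over $w=0$ and $w=\infty$.} Over $w=0$ use the coordinate
$z=re^{i\theta}$ with $z^c=w$. Then $e^{\varrho s}=r^{\sqrt{pq}}$,
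$(\nu+\gamma)\varphi=p\theta$ and $(\nu-\gamma)\varphi=q\theta$. Moreover
\[
  \frac1{1-\lambda_0}=J\sqrt q,\qquad\frac1{1+\lambda_0}=J\sqrt p,\qquad
  J=\frac{a+b}{2ab\sqrt c}.
\]
Put $\varkappa_0=-J\lambda_0c_0\neq0$. If $\nu<\frac12$, then $g_1$ is of higher order
than $g_0$, and we put $\varkappa_1=0$. If $\nu=\frac12$, then $\lambda_1=-\lambda_0$
and $g_1=c_1r^{\sqrt{pq}}e^{i(p+q)\theta}$, and we put $\varkappa_1=Jc_1$. Let
$\zeta_\pm$ be the left side of \eqref{eq:fzero}. Then $(\zeta_+,\bar\zeta_-)$
represents $f$ in holomorphic coordinates on $\X$ which are unitary at the origin, and
\eqref{eq:fzero} becomes
\[
  \begin{pmatrix}\zeta_+\\\bar\zeta_-\end{pmatrix}
  =r^{\sqrt{pq}}
  \begin{pmatrix}\varkappa_1&\bar\varkappa_0\\
  -\varkappa_0&\bar\varkappa_1\end{pmatrix}
  \begin{pmatrix}\sqrt p\,e^{iq\theta}\\\sqrt q\,e^{-ip\theta}\end{pmatrix}
  +O\bigl(r^{\sqrt{pq}+\epsilon}\bigr).
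\]
This is a cone point of type $(q,p)$. By equivariance, so are all points over $0$. By
Lemma~\ref{th:symmetry}, the points over $\infty$ are cone points of type $(p,q)$.

By \eqref{eq:A} we have $\mas=-\frac1n\,d\arg w$. So $f$ is not minimal, and it is a
closed stationary surface by Lemma~\ref{th:stationary}.

\emph{Multiple covers.} Suppose that $f$ factors through a nonconstant holomorphic map
$\pi:\Sigma\to\Sigma'$. Let $\pi_1,\pi_2$ be the projections to $\Sigma$ from a
component of the normalization of $\Sigma\times_{\Sigma'}\Sigma$. Then
$f\circ\pi_1=f\circ\pi_2$, so $\pi_1^*\mas=\pi_2^*\mas$, and $w\circ\pi_1$ is a
constant multiple of $w\circ\pi_2$. Take a point at which $w\circ\pi_1=1$. At both of
its images $f$ is immersed, so $\pi$ is unbranched there. Hence $\pi_1$ and $\pi_2$
are unbranched at this point. As $dw/w$ vanishes on $\Sigma$ exactly over $w=1$, the
constant is $1$.

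Thus $\pi_2$ is $\pi_1$ followed by an element of $\Gamma$, and this element fixes the
image of $f$ pointwise. If it were nontrivial, one component of $f$ would be constant,
which is impossible for a Lagrangian immersion. So $\pi_1=\pi_2$ on every component,
and $\pi$ has degree one.
\end{proof}

\begin{corollary}\label{cor:main}
{\rm(i)} For every $g\ge0$ there is a closed stationary surface of genus $g$ in
$\bbS^2\times\bbS^2$ with exactly two cone points, both modeled on stable cones.

\noindent{\rm(ii)} For all coprime $p>q\ge1$ and every $n>p+q$ prime to $p+q$, there is
a closed stationary surface in $\bbS^2\times\bbS^2$, not multiply covered, whose
singularities are $n$ cone points of type $(p,q)$ and $n$ of type $(q,p)$.
\end{corollary}

\begin{proof}
For $g\ge1$ take $(p,q)=(g+1,g)$ and $n=2g+1$, so that $k=d=1$. For $g=0$ use
Lemma~\ref{th:sphere} with $(p,q)=(2,1)$. In (ii) we have $d=n$.
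\end{proof}

\begin{remark}
In a K\"ahler--Einstein manifold the Maslov indices of the cone points add up to zero
\cite{SchW}, so two is the least positive number of cone points. The cone points in
Theorem~\ref{thm:main} are counted on $\Sigma$. Those over $w=0$ have a common image in
$\X$, since they are mapped to a fixed point of $\Gamma$, and so do those over
$w=\infty$.
\end{remark}

\section{Open Problems}

\textbf{1. Other ambient spaces.}
The question in \cite{GaiOR} also concerns $\C^2$ and Calabi--Yau manifolds, which our
construction does not reach. The representation of \cite{HelR} is available in
$\mathbb{CP}^2$. There a local system on the thrice-punctured sphere is in general not
determined by its local monodromies, so additional symmetry would be needed.

\vspace{1mm}
\textbf{2. Configurations of cone points.}
In our examples the cones come in oppositely oriented pairs, all of one type. It would
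be interesting to know which lists of cones with total Maslov index zero occur in a
given genus, and which of the surfaces in Corollary~\ref{cor:main}(i) are stable.

\end{document}
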